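# The canonical base property in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that separably closed fields of finite degree of imperfection have the canonical base property. This completes the jet-space programme of Pillay and Ziegler for these fields, where inseparability had confined it to very thin types. For thin types the proof is elementary. It yields the Zilber dichotomy for those types, and a Mordell–Lang theorem for commutative algebraic groups, without Zariski geometries. In the opposite direction, for every prime $p$ we construct an $\aleph_1$-categorical theory, interpretable in $\mathrm{ACF}_p$, without the canonical base property. This answers a question of Hrushovski, Palacín and Pillay.

## 1. Introduction

A stable theory has the *canonical base property* (CBP) if, whenever $\operatorname{tp}(a/C)$ has finite $U$-rank, $B\supseteq C$ and $c=\operatorname{Cb}(\operatorname{stp}(a/B))$, the type $\operatorname{stp}(c/Ca)$ is almost internal to the family of non-locally-modular minimal types. It is the model-theoretic form of a theorem of Campana and Fujiki on cycle spaces. It is also the hypothesis of the main results of Moosa–Pillay [MP], Chatzidakis [Ch, §2] and Moosa [Mo] on internality criteria, Moishezon types and coreductions.

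### Previous results

Pillay and Ziegler [PZ] proved the CBP for differentially closed fields and for existentially closed difference fields of characteristic zero. Chatzidakis [Ch] extended the second result to all characteristics. We address two problems that remained in characteristic $p$.

The first concerns separably closed fields. Let $\mathcal U$ be a large saturated separably closed field of characteristic $p$ and degree of imperfection $e$, with $1\le e<\infty$. Put $k=\bigcap_n\mathcal U^{p^n}$. A type $\operatorname{tp}(a/K)$ over a model is *thin* if the field generated over $K$ by all Hasse derivatives of $a$ has finite transcendence degree. It is *very thin* if this field is separably algebraic over a finitely generated extension of $K$. We have
$$\text{very thin}\ \Longrightarrow\ \text{thin}\ \Longrightarrow\ \text{finite $U$-rank}.$$
Pillay and Ziegler proved the CBP for very thin types. This recovers only some cases of Hrushovski's Mordell–Lang theorem [Hr], which needs thin types. The jet spaces of Moosa and Scanlon [MS] likewise require a separability hypothesis. Benoist, Bouscaren and Pillay [BBP1, §1] write: "It is still open whether the approach can be tweaked so as to work in general in the characteristic $p$ case."

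The second problem concerns counterexamples. Hrushovski, Palacín and Pillay [HPP] gave an $\aleph_1$-categorical theory without the CBP, interpretable in $\mathrm{ACF}_0$. It depends on derivations of the field, and a perfect field of characteristic $p$ has no nonzero derivation. They raised the possibility that "any theory interpretable in $\mathrm{ACF}_p$ has the CBP" [HPP, §3.1]. Loesch and Palacín [LP] gave supporting evidence from commutative rings.

### New results

We name a $p$-basis of $\mathcal U$. This does not affect the CBP, since the $p$-basis can be chosen independent from any given data. A *model* is a small elementary substructure of $\mathcal U$. Juxtaposition of fields denotes their compositum.

**Theorem A.** *Let $K\subseteq A$ be models with $\operatorname{trdeg}(A/K)<\infty$. There is a model $L\supseteq A$ such that*
$$\operatorname{Cb}(A/B)\subseteq Lk\qquad\text{for every model }B\supseteq K.$$

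**Theorem B.** *Separably closed fields of finite degree of imperfection have the CBP. More precisely, if $\operatorname{tp}(a/C)$ has finite $U$-rank, $B\supseteq C$ and $c=\operatorname{Cb}(\operatorname{stp}(a/B))$, then $\operatorname{stp}(c/Ca)$ is internal to $k$.*

For thin types, Theorem B is immediate from Theorem A. The passage to non-thin types uses the known dichotomy for minimal types (Fact 5.1). Theorems A, C and D do not use it.

**Theorem C.** *Let $k_0$ be algebraically closed of characteristic $p$, and let $K$ be the separable closure of a finitely generated transcendental extension of $k_0$. Let $G$ be a connected commutative algebraic group over $K$, and $\varphi$ a $K$-endomorphism of $G$ with zero differential. Let $\Gamma\le G(K)$ satisfy $\varphi\Gamma\subseteq\Gamma$ and $[\Gamma:\varphi\Gamma]<\infty$.*

*Let $X\subseteq G$ be a geometrically irreducible closed subvariety in which $X\cap\Gamma$ is Zariski dense, and let $S$ be its reduced stabilizer over $\overline K$. Then there are a connected commutative algebraic group $G_0$ and an irreducible subvariety $X_0\subseteq G_0$, both over $k_0$, and a homomorphism $h:G_0\to G/S$ over $\overline K$, such that $X/S$ is a translate of the closure of $h(X_0)$.*

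For $G$ semiabelian and $\varphi=[p]$ this is Hrushovski's theorem, of which other proofs avoiding Zariski geometries are known [Rö, BBP1, BBP2]. Theorem C also applies to unipotent groups, for example to Anderson modules of special characteristic. For Drinfeld modules, compare Ghioca [Gh].

**Theorem D.** *For every prime $p$ there is an $\aleph_1$-categorical theory, interpretable without parameters in $\mathrm{ACF}_p$, which does not have the CBP.*

The main new step towards Theorem A is Proposition 3.2. The Hasse derivatives of an element of $A$ may be arbitrarily inseparable. We show that for the elements which determine the dependence between $A$ and $B$, the inseparability over $B$ is bounded. That is enough for a jet argument.

## 2. Preliminaries

We use basic stability theory as in [Pi]. A bar over a field denotes its algebraic closure inside a fixed algebraic closure $\overline{\mathcal U}$.

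Let $T=(T_1,\dots,T_e)$ be the named $p$-basis. There is a unique ring homomorphism
$$D:\mathcal U\to\mathcal U[[t_1,\dots,t_e]],\qquad D(x)=\sum_{\nu\in\mathbb N^e}D_\nu(x)t^\nu,$$
with $D_0=\mathrm{id}$ and $D(T_i)=T_i+t_i$. The maps $D_\nu$ are $\emptyset$-definable and satisfy
$$D_\nu(xy)=\sum_{\mu\le\nu}D_\mu(x)D_{\nu-\mu}(y),\qquad D_\mu D_\nu=\binom{\mu+\nu}{\nu}D_{\mu+\nu}.\tag{1}$$
The common kernel of the $D_\nu$ with $\nu\ne0$ is the algebraically closed field $k$. A *$D$-field* is a subfield closed under all $D_\nu$. For an integer $q$, we write $\nu<q$ if every component of $\nu$ is less than $q$.

We use the following standard facts [De, Zi].

* **(F1)** The theory is stable and eliminates imaginaries. For small $C$, the set $\operatorname{acl}(C)$ is a model. It is the relative algebraic closure in $\mathcal U$ of the $D$-field generated by $C$ and $T$.
* **(F2)** If $A$ is a model, then $\mathcal U$ and $\overline A$ are linearly disjoint over $A$. Also, $A$ and $k$ are linearly disjoint over $A\cap k$, and $Ak$ is definably closed.
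* **(F3)** Two models are independent over a common submodel if and only if they are algebraically disjoint, or equivalently linearly disjoint, over it.
* **(F4)** For models $A,B$, the canonical base $\operatorname{Cb}(A/B)$ is the definable closure of the fields of definition of the varieties $\operatorname{loc}(a/B)$, where $a$ ranges over finite tuples from $A$.

For models $X,Y$, say that $X$ is *thin over* $Y$ if $\operatorname{trdeg}(XY/Y)<\infty$. This relation is transitive. By (F1), a type $\operatorname{tp}(a/K)$ is thin exactly when $\operatorname{acl}(Ka)$ is thin over $K$. By (F3), thinness is preserved by extensions and by nonforking restrictions.

## 3. Bounding inseparability

The first lemma is analogous to the linear disjointness step in the Stepanov–Bombieri method [Bo].

**Lemma 3.1.** *Let $\Lambda\subseteq\overline{\mathcal U}$ be an algebraically closed field and $V\subseteq\overline{\mathcal U}$ a finite-dimensional $\Lambda$-subspace. Let $b_1,\dots,b_r$ be linearly independent over $\Lambda$. For all sufficiently large powers $q$ of $p$, the equation*
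$$\sum_j v_jb_j^q=0,\qquad v_j\in V,$$
*has only the zero solution.*

*Proof.* Let $u_1,\dots,u_m$ be a basis of $V$, and let $F$ be generated over $\Lambda$ by the $u_i$ and $b_j$. Since $F/\Lambda$ is finitely generated, $\bigcap_qF^q=\Lambda$.

The dimension of the $F^q$-span of the $u_i$ is nondecreasing in $q$, so it is constant for $q\ge q_0$, say. A maximal $F^{q_0}$-independent subfamily of the $u_i$ is then maximal $F^q$-independent for every $q\ge q_0$. If some $u_i$ were left out, its unique coefficients with respect to this subfamily would lie in $\bigcap_qF^q=\Lambda$, which is impossible. So the $u_i$ are independent over $F^q$ for $q\ge q_0$.

Now write $v_j=\sum_i c_{ij}u_i$ with $c_{ij}\in\Lambda$. The equation becomes
$$\sum_i u_i\Big(\sum_jc_{ij}^{1/q}b_j\Big)^q=0.$$
For $q\ge q_0$ every inner sum vanishes, so all $c_{ij}$ are zero. ∎

For the rest of this section and the next, fix models $K\subseteq A$ with $d=\operatorname{trdeg}(A/K)<\infty$. Given a model $B\supseteq K$, choose a transcendence basis $z=(z_1,\dots,z_s)$ of $AB$ over $B$, and put
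$$M=\overline B(z)^{\mathrm{sep}},\qquad M_n=M^{1/p^n}.$$
Every element of $A$ lies in some $M_n$.

**Proposition 3.2.** *Let $b_1,\dots,b_r\in B$ be linearly independent over $A$. Suppose that $a_1,\dots,a_r\in A$ and*
$$b_0:=\sum_{j=1}^r a_jb_j\in B.$$
*Then there is $N$ such that $D_\nu(a_j)\in M_N$ for all $j$ and all $\nu$.*

*Proof.* The tuple $z$ is a $p$-basis of $M$. So the derivations $\partial_i=\partial/\partial z_i$ of $M$ have common kernel $M^p$.

Let $E=M\cap\overline A$. This field contains $\overline K$ and has transcendence degree at most $d$ over it. Every finitely generated subextension $E'/\overline K$ satisfies $[E':E'^p]\le p^d$. Any $p^d+1$ elements of $E$ are therefore dependent over $E^p$, so $[E:E^p]\le p^d$. The $\partial_i$ are $E^p$-linear and $E^p\subseteq\overline A$. Hence
$$V=\operatorname{span}_{\overline A}\{\partial_i x:\ x\in E,\ 1\le i\le s\}$$
is finite-dimensional over $\overline A$. By (F2), the $b_j$ with $j\geq 1$ are independent over $\overline A$. Choose $N$ such that the conclusion of Lemma 3.1 holds for this $V$ and all $q>p^N$.

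We use induction on $|\nu|$. By (1),
$$\sum_jD_\nu(a_j)b_j=D_\nu(b_0)-\sum_j\ \sum_{\mu\le\nu,\ \mu\ne\nu}D_\mu(a_j)D_{\nu-\mu}(b_j).\tag{2}$$
The right side lies in $M_N$, by the induction hypothesis and because $B$ is a $D$-field. For $\nu=0$ it is just $b_0$.

Put $x_j=D_\nu(a_j)\in A$. Let $n\ge N$ be least such that all $x_j$ lie in $M_n$. Suppose $n>N$, and put $q=p^n$. Then $x_j^q\in E$, and (2) gives
$$\sum_jx_j^qb_j^q\in M^{p^{n-N}}\subseteq M^p.$$
Applying $\partial_i$, we get
$$\sum_j\partial_i(x_j^q)\,b_j^q=0.$$
The coefficients belong to $V$, so they all vanish. This holds for every $i$, so $x_j^q\in M^p$ for every $j$. Thus all $x_j$ lie in $M_{n-1}$, a contradiction. Hence $n=N$. ∎

## 4. Proof of Theorem A

We now adapt the jet argument of [PZ]. We take jets of $D$-fields that need not be finitely generated as fields.

A *$D$-module* is a finite-dimensional $\mathcal U$-vector space with additive operators $D_\nu$ such that $D_0=\mathrm{id}$ and (1) holds, with $x$ a scalar and $y$ a vector. A vector is *horizontal* if it is killed by all $D_\nu$ with $\nu\ne0$. The next lemma is standard (compare [PZ]).

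**Lemma 4.1.** *Every $D$-module has a horizontal basis. The coordinates of a horizontal vector in such a basis lie in $k$.*

*Proof.* For a power $q$ of $p$, put $\pi(v)=\sum_{\nu<q}(-T)^\nu D_\nu v$. If $\mu,\nu<q$ but $\mu+\nu\not<q$, then $\binom{\mu+\nu}{\nu}=0$ in characteristic $p$. So, modulo $(t_1^q,\dots,t_e^q)$,
$$\sum_\mu D_\mu(\pi v)t^\mu\equiv\sum_{\mu,\nu<q}\binom{\mu+\nu}{\nu}(-T-t)^\nu t^\mu D_{\mu+\nu}v=\pi(v).$$
Similarly,
$$\sum_{\mu<q}T^\mu\pi(D_\mu v)=\sum_{\rho<q}(T-T)^\rho D_\rho v=v.$$
Thus the vectors killed by all $D_\nu$ with $0\ne\nu<q$ span the module. This holds for every $q$, so saturation provides a horizontal basis. The second assertion follows from (1). ∎

### The choice of $L$

Let $F$ be a $D$-field with $K\subseteq F\subseteq A$. On $R=\mathcal U\otimes_KF$, define
$$D_\nu(u\otimes f)=\sum_{\mu\le\nu}D_\mu u\otimes D_{\nu-\mu}f.$$
These operators satisfy (1). They preserve the kernel $\mathfrak m$ of the multiplication map $R\to\mathcal U$, and hence its powers.

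The extension $F/K$ is separable by (F2). So $\Omega_{F/K}$ is a direct limit of spaces $F\otimes_{F'}\Omega_{F'/K}$ of dimension at most $d$, where $F'/K$ is finitely generated. Hence
$$\mathfrak m/\mathfrak m^2\cong\mathcal U\otimes_F\Omega_{F/K}$$
has dimension at most $d$. Each $\mathfrak m^i/\mathfrak m^{i+1}$ is a quotient of a symmetric power of this space. Therefore
$$P_n(F)=R/\mathfrak m^n$$
is finite-dimensional, and is a $D$-module. Write $[f]$ for the class of $1\otimes f$.

For each pair $(F,n)$, fix a horizontal basis of $P_n(F)$. Let $L$ be a model containing $A$ and the coordinates, in these bases, of all $[f]$ with $f\in F$. This requires only a small set of elements. **The model $L$ does not depend on $B$.**

Now let $B\supseteq K$ be a model, with fields $M_n$ as in Section 3.

**Proposition 4.2.** *Let $F$ be a $D$-field with $K\subseteq F\subseteq A\cap M_N$ for some $N$. Suppose $f_1,\dots,f_m\in F$ are linearly independent over $B$, and*
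$$f_0=\sum_{i=1}^mc_if_i\in F,\qquad c_i\in B.$$
*Then all $c_i$ lie in $Lk$.*

*Proof.* Put $w=z^{1/p^N}$. The field $M_N$ is separably algebraic over $\overline B(w)$. By Hensel's lemma, $w_i\mapsto w_i+\varepsilon_i$ extends to a $\overline B$-algebra homomorphism
$$\theta:M_N\to\overline{\mathcal U}[[\varepsilon_1,\dots,\varepsilon_s]],\qquad\theta(x)\equiv x\pmod{(\varepsilon)}.$$

The induced map $\overline{\mathcal U}\otimes_{\overline B}M_N\to\overline{\mathcal U}[[\varepsilon]]$ is injective. Indeed, it is injective on the polynomial ring $\overline{\mathcal U}\otimes_{\overline B}\overline B[w]$, and hence on its localization $\overline{\mathcal U}\otimes_{\overline B}\overline B(w)$. The whole ring is integral over this localization, and is a domain because $\overline B$ is algebraically closed. So a nonzero kernel would meet the localization nontrivially.

By (F2), the elements $f_1,\dots,f_m$ are independent over $\overline B$. Hence $\theta(f_1),\dots,\theta(f_m)$ are independent over $\overline{\mathcal U}$. Choose $n$ such that they remain independent modulo $(\varepsilon)^n$.

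Let $I_F$ be the kernel of the multiplication map $B\otimes_KF\to\mathcal U$. Let $W\subseteq P_n(F)$ be the $\mathcal U$-span of its image. Since $B$ and $F$ are $D$-fields, $W$ is a $D$-submodule. By definition,
$$[f_0]-\sum_ic_i[f_i]\in W.$$
The homomorphism $R\to\overline{\mathcal U}[[\varepsilon]]$ given by $u\otimes f\mapsto u\theta(f)$ sends $\mathfrak m$ into $(\varepsilon)$. It kills $I_F$, because $\theta$ is $B$-linear. By the choice of $n$, the vectors $[f_1],\dots,[f_m]$ are therefore linearly independent modulo $W$.

Take a horizontal basis $\omega_1,\dots,\omega_h$ of $W$. The linear system
$$[f_0]=\sum_iX_i[f_i]+\sum_lY_l\omega_l$$
has a unique solution in $\mathcal U$, and in that solution $X_i=c_i$. In the fixed horizontal basis of $P_n(F)$, the $[f_i]$ have coordinates in $L$, and the $\omega_l$ have coordinates in $k$. So the solution lies in $Lk$. ∎

### Conclusion of the proof

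Put $B_0=B\cap Lk$, and let $I_A$ be the kernel of the multiplication map $B\otimes_KA\to\mathcal U$. We show that $I_A$ is generated as an ideal by elements of $B_0\otimes_KA$.

Choosing a maximal $A$-linearly independent subset of $B$, we see that $I_A$ is spanned over $A$ by elements
$$\rho=b_0\otimes1-\sum_{j=1}^rb_j\otimes a_j,$$
where $b_1,\dots,b_r$ are independent over $A$ and $b_0=\sum a_jb_j$.

Fix such a $\rho$, and let $F$ be generated over $K$ by all the $D_\nu(a_j)$. This is a $D$-subfield of $A$, and $\rho\in I_F$. By Proposition 3.2, $F\subseteq M_N$ for some $N$.

In the same way, $I_F$ is spanned over $B$ by elements
$$1\otimes f_0-\sum_{i=1}^mc_i\otimes f_i,$$
where $f_1,\dots,f_m$ are independent over $B$ and $f_0=\sum c_if_i$. By Proposition 4.2, these elements lie in $B_0\otimes_KA$. This proves the assertion about $I_A$.

It follows that $B\otimes_{B_0}B_0[A]\to\mathcal U$ is injective. So every variety $\operatorname{loc}(a/B)$, with $a$ from $A$, is defined over $B_0$. By (F4) and (F2),
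$$\operatorname{Cb}(A/B)\subseteq\operatorname{dcl}(B_0)\subseteq Lk.$$
This proves Theorem A. ∎

As in [PZ], we get a direct proof of Hrushovski's dichotomy, now for all thin types.

**Corollary 4.3.** *A thin minimal type is either locally modular or nonorthogonal to the generic type of $k$.*

*Proof.* Suppose the type $r$, over a model $K$, is not locally modular. There are a finite tuple $a$ of realizations of $r$, a model $B\supseteq K$, and an element $c\in\operatorname{Cb}(a/B)$ outside $A=\operatorname{acl}(Ka)$. The element $c$ is algebraic over $K$ and realizations of $r$. By Theorem A, $\operatorname{tp}(c/A)$ is internal to $k$. Any minimal extension of this type is therefore nonorthogonal both to $r$ and to the generic type of $k$. ∎

## 5. Proof of Theorem B

We use two published results. The first is due to Hrushovski [Hr] for thin types. The general case follows from Delon's theorem that all minimal types are Zariski, together with [HZ]; see [De, BD].

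**Fact 5.1.** *Every minimal type in $\mathcal U$ is either locally modular, and hence one-based, or nonorthogonal to the generic type of $k$.*

In the second case the type is thin, by (F3).

**Fact 5.2** ([Wa2]). *A type analysable in one-based types is one-based. In particular, this holds for a type almost internal to one-based types.*

The reduction below is a form of Chatzidakis's analysability theorem for canonical bases ([Ch]; see also [PW]). We prove it here because our theory is not superstable.

Write $\overline{\operatorname{Cb}}=\operatorname{acl}\circ\operatorname{Cb}$. A model has *finite rank over* $K$ if it is $\operatorname{acl}(Ka)$ for a finite tuple $a$ with $U(a/K)<\infty$. If $A$ has finite rank over $K\subseteq B$, then $\overline{\operatorname{Cb}}(A/B)$ is algebraic over finitely many terms of a Morley sequence in $\operatorname{tp}(A/B)$. So it also has finite rank over $K$.

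**Lemma 5.3.** *If $A$ has finite rank over $K$ and $B\supseteq K$ is a model, then $\overline{\operatorname{Cb}}(A/B)$ is thin over $A$.*

*Proof.* We may assume $B=\overline{\operatorname{Cb}}(A/B)$. We use induction on $U(A/K)$, the case $A=K$ being trivial.

The last step of a semiminimal analysis gives a model $K\subseteq A'\subsetneq A$ such that $\operatorname{tp}(A/A')$ is almost internal to the conjugates of one minimal type. By Facts 5.1 and 5.2, $\operatorname{tp}(A/A')$ is thin or one-based. By induction, $B'=\overline{\operatorname{Cb}}(A'/B)$ is thin over $A'$, and hence over $A$.

Take a Morley sequence $A_1,\dots,A_n$ in $\operatorname{tp}(A/B)$ with $B\subseteq\operatorname{acl}(A_1\dots A_n)$. Let $A_i'\subseteq A_i$ correspond to $A'$. Then $A_1'\dots A_n'$ is independent from $B$ over $B'$. So $\operatorname{tp}(B/B')$ is almost internal to the types $\operatorname{tp}(A_i/A_i')$, and is itself thin or one-based.

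If it is thin, we are done by transitivity. If it is one-based, then $B$ is independent from $AB'$ over $E=B\cap\operatorname{acl}(AB')$. Hence
$$B=\overline{\operatorname{Cb}}(A/B)\subseteq E\subseteq\operatorname{acl}(AB'),$$
and the last model is thin over $A$. ∎

The next argument is a version of [MP, Lemma 2.2].

**Lemma 5.4.** *Let $A,B$ be models of finite rank over $E=A\cap B$, each thin over the other. Then $A$ is thin over $E$.*

*Proof.* Mutual thinness is an automorphism-invariant equivalence relation on models. The group $\mathcal G$ generated by $\operatorname{Aut}(\mathcal U/A)$ and $\operatorname{Aut}(\mathcal U/B)$ preserves the class containing $A$ and $B$. So $\sigma A$ is thin over $A$ for all $\sigma\in\mathcal G$. Also, $\mathcal G$ fixes $E$ pointwise.

Choose $\sigma\in\mathcal G$ maximizing $U(\sigma A/AB)$. Choose $\tau\in\operatorname{Aut}(\mathcal U/A)$ with $\tau\sigma A$ independent from $B$ over $A$. Then
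$$U(\sigma A/A)=U(\tau\sigma A/AB)\le U(\sigma A/AB).$$
So $\sigma A$ is independent from $AB$ over $A$. The same argument gives independence over $B$. Hence $\operatorname{Cb}(\sigma A/\operatorname{acl}(AB))\subseteq E$.

Thus $\sigma A$ is independent from $A$ over $E$, and is thin over $A$. So $\sigma A$ is thin over $E$, and therefore so is $A$. ∎

*Proof of Theorem B.* Put $K=\operatorname{acl}(C)$ and $A=\operatorname{acl}(Ca)$. Replace $B$ by $\overline{\operatorname{Cb}}(A/\operatorname{acl}(B))$. Then $c\subseteq\operatorname{Cb}(A/B)$. Put
$$A'=\overline{\operatorname{Cb}}(B/A),\qquad B_0=\operatorname{Cb}(A'/B).$$

By (F3), $A$ and $A'B$ are linearly disjoint over $A'$. By (F4), $A'B_0$ and $B$ are linearly disjoint over $B_0$. By transitivity, $AB_0$ and $B$ are linearly disjoint over $B_0$. Hence
$$\operatorname{Cb}(A/B)=\operatorname{Cb}(A'/B).$$
In particular, $B=\overline{\operatorname{Cb}}(A'/B)$. We also have $A'=\overline{\operatorname{Cb}}(B/A')$. By Lemma 5.3, each of $A'$ and $B$ is thin over the other. By Lemma 5.4, $A'$ is thin over $E=A'\cap B$.

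Apply Theorem A to $E\subseteq A'$, obtaining $L$. For every $\sigma\in\operatorname{Aut}(\mathcal U/A)$,
$$\sigma(c)\subseteq\operatorname{Cb}(A'/\sigma B)\subseteq Lk.$$
So all realizations of $\operatorname{stp}(c/Ca)$ lie in $\operatorname{dcl}(L\cup k)$. ∎

Chatzidakis [Ch] derived the following properties from the CBP; they are stated for finite-rank types in stable theories in [Mo, §3.1 and §4]. By Theorem B and Fact 5.1, they hold in $\mathcal U$.

**Corollary 5.5.** *Suppose $U(a/C)<\infty$ and $b=\overline{\operatorname{Cb}}(a/Cb)$.*

1. *The type $\operatorname{tp}(b/\operatorname{acl}(Ca)\cap\operatorname{acl}(Cb))$ is almost internal to $k$.*
2. *The type $\operatorname{stp}(b/Ca)$ is Moishezon to $k$ over $C$. That is, whenever $\operatorname{stp}(a/Cd)$ is almost internal to $k$, so is $\operatorname{stp}(b/Cd)$.*
3. *Coreductions exist. That is, there is a least algebraically closed $E$, with $C\subseteq E\subseteq\operatorname{acl}(Ca)$, such that $\operatorname{tp}(a/E)$ is almost internal to $k$.*

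## 6. Proof of Theorem C

The deduction follows the pattern of [Hr] and [PZ]. We use two standard facts about groups.

* **Zilber's indecomposability theorem** (see [Wa1]). Let $Q$ be the set of realizations of a stationary type in a coset of a type-definable commutative group of finite $U$-rank. Then $Q-Q$ generates a connected type-definable subgroup.
* **The Weil–Hrushovski theorem**, applied to the stably embedded pure algebraically closed field $k$ (see [Hr, BD]). A connected type-definable group contained in $\operatorname{dcl}(L\cup k)$, with $L$ small, is definably isomorphic to $G_0(k)$ for a connected algebraic group $G_0$ over $k$.

Replacing $K$ by some $K^{1/p^n}$, we may assume that $S$ and the quotient map $G\to G'=G/S$ are defined over $K$. Regard $K$ as a model in $\mathcal U$, with $e=\operatorname{trdeg}(K/k_0)$. Then $K\cap k=k_0$.

**Step 1: a thin group.** Each $\varphi^n\Gamma$ has finite index in $\Gamma$. So there are nested cosets $\gamma_n+\varphi^n\Gamma$, each meeting $X$ in a dense set. By saturation, the set
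$$Y=\bigcap_n\big(\gamma_n+\varphi^nG(\mathcal U)\big)$$
contains a point that is Zariski generic in $X$ over $K$. The set $Y$ is a coset of $H=\bigcap_n\varphi^nG(\mathcal U)$, and both are type-definable over $K$.

Since $d\varphi=0$, the map $\varphi^n$ factors through the $n$-th relative Frobenius. Hence, for each $n$, any $y\in H$ is rational over a field $K(u)$ of transcendence degree at most $\dim G$ over $K$, where $u$ is a tuple from $\mathcal U^{p^n}$. This field is closed under the $D_\nu$ with $\nu<p^n$. Letting $n$ grow, we see that $\operatorname{tp}(y/K)$ is thin, of transcendence degree at most $\dim G$.

Let $H',Y',X'$ be the images of $H,Y,X$ in $G'$. The variety $X'=X/S$ has trivial set-theoretic stabilizer. Fix $a\in Y'$ that is Zariski generic in $X'$ over $K$.

**Step 2: internality.** Let $c$ be generic in $H'$ over $Ka$. Put $A=\operatorname{acl}(Kc)$, and take $L$ from Theorem A.

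The point $b=a+c$ is generic in $Y'$ over $Ka$, so it is independent from $a$ over $K$. Therefore the locus of $c$ over $B=\operatorname{acl}(Kb)$ is $b-X'$. An automorphism fixing $\operatorname{Cb}(A/B)$ pointwise fixes $K$ and preserves this locus. Since $X'$ has trivial stabilizer, it fixes $b$. Thus $b\in G'(Lk)$, and so $a\in G'(Lk)$.

The same argument, with the same $L$, applies to every conjugate of $a$ over $A$. So the set $Q$ of realizations of $\operatorname{tp}(a/A)$ lies in $G'(Lk)$.

**Step 3: the homomorphism.** By the two facts above, there is a definable isomorphism $f$ from some $G_0(k)$ onto the group generated by $Q-Q$. Enlarge $L$ so that $a$ and $f$ are defined over $L$, and $G_0$ is defined over $L\cap k$.

For $g\in G_0(k)$ generic over $L$, the point $f(g)$ is rational over $\operatorname{dcl}(Lg)=L(g^{1/p^\infty})$. After replacing $G_0$ by a Frobenius twist, $f$ is therefore given generically by a rational map. That map is generically additive, so it extends to a homomorphism of algebraic groups $h:G_0\to G'$. It agrees with $f$ on $G_0(k)$, since every point is a sum of two generic points.

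Take $a'\in Q$ independent from $L$ over $A$. Since $a$ is independent from $A$ over $K$, the locus of $a'$ over $L$ is $X'$. Let $X_0$ be the locus of $f^{-1}(a'-a)$ over $L$. By (F2), $X_0$ is defined over $L\cap k$, and
$$X'=a+\overline{h(X_0)},\tag{3}$$
where the bar denotes Zariski closure.

**Step 4: descent to $k_0$.** Spread out $G_0$ and $X_0$ over a finitely generated $k_0$-algebra $R\subseteq k$. Spread out $h$ and $a$ over a finitely generated $\overline K$-algebra $R'\subseteq\overline{\mathcal U}$ containing $R$. After localizing, we may assume that the geometric fibres of $G_0$ are connected algebraic groups, that those of $X_0$ are irreducible varieties, and that (3) holds in each fibre.

By (F2), and since $k_0$ is algebraically closed, $k$ and $\overline K$ are linearly disjoint over $k_0$. So
$$\operatorname{Spec}R'\to\operatorname{Spec}(R\otimes_{k_0}\overline K)$$
is dominant. Its image contains a nonempty open set, and hence a point coming from a $k_0$-point of $\operatorname{Spec}R$. Specializing at a $\overline K$-point above it proves Theorem C. ∎

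## 7. Proof of Theorem D

This section is independent of the preceding ones. Let $\mathbb K$ be a large saturated algebraically closed field of characteristic $p$. As in [HPP], we construct a cover of the field with many automorphisms. Here they come from a sparse definable graph.

### A sparse graph

Call distinct points $x,y\in\mathbb K^3$ *adjacent*, and write $x\sim y$, if
$$x_3=y_2^p+x_1y_1^p+x_2y_1^{2p},\qquad y_3=x_2^p+y_1x_1^p+y_2x_1^{2p}.\tag{4}$$
This relation is symmetric. A neighbour $y$ of $x$ is determined by $y_1$: the first equation gives $y_2$, and then the second gives $y_3$.

Fix any algebraically closed subfield $k_0\subseteq\mathbb K$, and call the vertices in $k_0^3$ *constant*.

**Lemma 7.1.** *Let $\mathcal E$ be a finite set of edges, each with at least one nonconstant endpoint. If these edges have $v$ distinct nonconstant endpoints in total, then $|\mathcal E|\le2v$. In particular, a nonconstant vertex has at most two constant neighbours.*

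*Proof.* Let $F$ be generated over $k_0$ by the coordinates of all the endpoints. Then $\bigcap_nF^{p^n}=k_0$. For a nonconstant endpoint $x$, let $\ell(x)$ be the largest $n$ such that all coordinates of $x$ lie in $F^{p^n}$. For constant $x$, put $\ell(x)=\infty$.

Orient each edge as $x\to y$ with $\ell(x)\le\ell(y)$, breaking ties arbitrarily. Every edge starts at a nonconstant vertex. It suffices to show that at most two edges start at a given $x$.

Put $n=\ell(x)$ and $x'=x^{1/p^n}$, taking roots coordinatewise. Some coordinate of $x'$ lies in $F\setminus F^p$. So there is a derivation $\delta$ of $F$ with $\delta x'\ne0$.

If $x\to y$, then $y'=y^{1/p^n}$ has coordinates in $F$, and $(x',y')$ satisfies (4). Applying $\delta$ to the first equation gives
$$\delta x_3'=(\delta x_1')\,(y_1')^p+(\delta x_2')\,(y_1')^{2p}.$$
So $(y_1')^p$ is a root of a nonzero polynomial of degree at most two that does not depend on $y$. There are thus at most two possibilities for $y_1$, and hence for $y$. ∎

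Let $P\cong\mathbb K^7$ be the space of polynomials in one variable of degree at most $6$. Call a family $(g_x)_{x\in\mathbb K^3}$ of elements of $P$ *compatible* if
$$g_x(y_1)=g_y(x_1)\qquad\text{whenever }x\sim y.$$

**Lemma 7.2.** *For every nonconstant vertex $o$, there is a compatible family that vanishes at all constant vertices and has $g_o\ne0$.*

*Proof.* Let $W=\bigoplus_xP_x^*$, with one copy of the dual of $P$ for each nonconstant vertex. Write $\operatorname{ev}_{x,s}\in P_x^*$ for evaluation at $s$, and interpret it as $0$ if $x$ is constant. For each edge $\eta=\{x,y\}$ with a nonconstant endpoint, order its endpoints and put
$$r_\eta=\operatorname{ev}_{x,y_1}-\operatorname{ev}_{y,x_1}.$$
Let $W_0$ be the span of the $r_\eta$. Compatible families vanishing at the constant vertices are exactly the linear forms on $W$ that kill $W_0$. So it suffices to show that $P_o^*\not\subseteq W_0$.

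Suppose $0\ne\lambda\in P_o^*\cap W_0$. Write $\lambda=\sum_{\eta\in\mathcal E}c_\eta r_\eta$, with $\mathcal E$ finite and all $c_\eta\ne0$. Let $v$ be the number of nonconstant endpoints of $\mathcal E$. One of them is $o$.

At any other nonconstant endpoint $x$, the $x$-component of the sum vanishes. This component is a nontrivial combination of evaluations at distinct points, one for each edge of $\mathcal E$ at $x$. Evaluations at seven or fewer distinct points are independent on $P$. So $x$ lies on at least eight edges of $\mathcal E$. By Lemma 7.1,
$$8(v-1)+1\le2|\mathcal E|\le4v.$$
Hence $v=1$, and every edge of $\mathcal E$ joins $o$ to a constant vertex.

There are at most two such edges in the whole graph. Therefore $\dim(P_o^*\cap W_0)\le2<7$. ∎

### The structure

Let $\mathcal M$ have two sorts: the field $\mathbb K$, and the set $\mathcal S=\mathbb K^3\times P$. Besides the field operations, its language consists of:

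* the projection $\mathcal S\to\mathbb K^3$;
* the action of $\mathbb K^7\cong P$ on $\mathcal S$ by translation in the second coordinate;
* the relation $R\big((x,u),(y,w)\big)$, defined by $x\sim y$ and $u(y_1)=w(x_1)$.

The structure $\mathcal M$ is interpretable without parameters in the field $\mathbb K$. So it is saturated and $\omega$-stable, and the structure induced on its field sort is that of a pure field.

Each fibre of the projection is a single regular orbit of $\mathbb K^7$. Hence no model has a proper elementary submodel with the same field sort. By $\omega$-stability, every model is then prime over its field sort. It follows that $\operatorname{Th}(\mathcal M)$ is $\aleph_1$-categorical. In particular, every minimal type is almost internal to $\mathbb K$.

For each compatible family $g$, the map
$$\sigma_g(x,u)=(x,u+g_x),$$
extended by the identity on $\mathbb K$, is an automorphism of $\mathcal M$.

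### Failure of the CBP

Choose $x_1,x_2,y_1,y_2$ algebraically independent over $\mathbb F_p$, and define $x_3,y_3$ by (4). Put $a=(x,0)$ and $b=(y,0)$ in $\mathcal S$. Then $R(a,b)$ holds.

The field $\mathbb F_p(x,y)$ has transcendence degree four and is algebraic over $\mathbb F_p(x,y_1)$. So $y_1$ is transcendental over $\mathbb F_p(x)$. Since $\mathcal M$ is interpreted in the field without parameters, $y_1\notin\operatorname{acl}(a)$. By symmetry, $x_1\notin\operatorname{acl}(b)$.

Let $c=\operatorname{Cb}(\operatorname{stp}(a/b))$. We claim that $b\in\operatorname{acl}(c)$. Take a Morley sequence $a^i=(x^i,u^i)$, $1\le i\le7$, in $\operatorname{stp}(a/b)$. The seven elements $x_1^i$ are distinct, and $R(a^i,b)$ holds for each $i$.

Apply Lemma 7.1 with $k_0$ the algebraic closure of $\mathbb F_p(x^1,x^2,x^3)$. The vertex $y$ has three constant neighbours, so it is constant. That is, $y$ is algebraic over $x^1,x^2,x^3$. By polynomial interpolation, $b$ is the only point above $y$ that is $R$-related to all seven $a^i$. Thus $b\in\operatorname{acl}(a^1,\dots,a^7)$. The Morley sequence is independent from $b$ over $c$, which proves the claim.

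Suppose the CBP holds. Then $\operatorname{stp}(c/a)$, and hence $\operatorname{stp}(b/a)$, is almost internal to $\mathbb K$. So there is a small $\mathcal N\prec\mathcal M$, containing $a$ and independent from $b$ over $a$, such that
$$b\in\operatorname{acl}(\mathcal N\cup\mathbb K).\tag{5}$$

Now let $k_0$ be the field sort of $\mathcal N$. Since $y_1\notin\operatorname{acl}(a)$, independence gives $y\notin k_0^3$. By Lemma 7.2, there is a compatible family $g$ vanishing on $k_0^3$ with $g_y\ne0$. The automorphisms $\sigma_{\lambda g}$, for $\lambda\in\mathbb K$, fix $\mathcal N\cup\mathbb K$ pointwise. They send $b$ to the infinitely many points $(y,\lambda g_y)$. This contradicts (5) and proves Theorem D. ∎
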